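# Mass gap of infinite volume $\Phi^4_3$ throughout the low temperature phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pure phases of the $\Phi^4_3$ quantum field theory have a mass gap whenever the spontaneous magnetisation is positive. No parameter is assumed to be small. The two phases satisfy all Osterwalder–Schrader axioms, they are invariant for the infinite volume $\Phi^4_3$ dynamic, and the periodic $\Phi^4_3$ measures converge to their symmetric mixture. The main new tool is a Harnack inequality for the magnetisation in an arbitrary non-negative potential, uniform in the ultraviolet cutoff.

## 1 Introduction

The $\Phi^4_3$ model is the measure on distributions over $\mathbf R^3$ formally proportional to $e^{-H(\phi)}d\phi$, where
$$H(\phi)=\int\Big(\frac12|\nabla\phi|^2+\frac r2\phi^2+\frac\lambda4\phi^4\Big)dx .$$
We fix $\lambda>0$. The renormalised mass parameter $r\in\mathbf R$ then plays the role of a temperature. On the torus of side $\ell$, renormalised lattice approximations converge to a measure $\mu_\ell$. It is invariant for the renormalised equation
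$$d\phi=(\Delta\phi-r\phi-\lambda\phi^3)\,dt+\sqrt2\,dW. \tag{1.1}$$

Duch, Hairer, Yi and Zhao [DHYZ25] constructed this dynamic on all of $\mathbf R^3$. At sufficiently high temperature they showed that its invariant measure is unique, satisfies the Osterwalder–Schrader (OS) axioms and has exponentially decaying correlations. They raised the problem of understanding low temperatures.

There the natural objects are the pure phases. Let $\mu_{\ell,h}\propto e^{h\int\phi}\mu_\ell$, set
$$\mu^+=\lim_{h\searrow0}\lim_{\ell\to\infty}\mu_{\ell,h},$$
and let $\mu^-$ be the image of $\mu^+$ under $\phi\mapsto-\phi$. These limits exist by Proposition B.1. The mean $M^+(r)$ of $\mu^+$ is the spontaneous magnetisation. It is non-increasing in $r$ and positive when $r$ is sufficiently negative [FSS76, CGW22]. We call $\{r:M^+(r)>0\}$ the *low temperature phase*. Our main result covers all of it.

**Theorem 1.1.** *Suppose that $M^+(r)>0$. Then $\mu^\pm$ satisfy the OS axioms of [GJ87, Section 6.1] and have a mass gap. That is, there is $m>0$ such that, for all Lipschitz functions $F,G$ and all $f,g\in C_c^\infty(\mathbf R^3)$,*
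$$\big|\mathrm{Cov}_{\mu^\pm}\big(F(\phi(f)),G(\phi(g(\cdot-x)))\big)\big|\lesssim e^{-m|x|}$$
*uniformly over $x\in\mathbf R^3$. The reconstructed Hamiltonian has a simple ground state and no spectrum in $(0,m)$.*

The second result relates these measures to the periodic ones and to the dynamic.

**Theorem 1.2.** *Suppose that $M^+(r)>0$. Then $\mu_\ell\to\frac12(\mu^++\mu^-)$ as $\ell\to\infty$. Both $\mu^+$ and $\mu^-$ are invariant for (1.1) on $\mathbf R^3$.*

**Remark 1.3.** We do not classify all invariant measures of (1.1), and we obtain no rate of convergence for the dynamic. The gap in Theorem 1.1 is that of the Hamiltonian of the quantum field theory.

### 1.1 Short literature review

The mass gap of weakly coupled $\Phi^4_3$ goes back to [FO76a, MS76], with other proofs in [BFS83, DHYZ25]. The whole regime of finite susceptibility is studied in [BD24] and, for the two-dimensional dynamic, in [BDW25]. Infinite volume states at arbitrary coupling were constructed in [FO76b, Par77], without a mass gap in the broken phase.

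For $\Phi^4_2$ at very low temperature, the pure phases and their mass gap were obtained by an expansion around mean field theory [GJS76]. For $\Phi^4_3$, symmetry breaking was proved in [FSS76]. Contour bounds and surface order large deviations at very low temperature were proved in [CGW22]. To our knowledge, a mass gap was not known at any point of the broken phase of $\Phi^4_3$.

For the Ising model, exponential decay of truncated correlations at all temperatures below the critical one is due to Duminil-Copin, Goswami and Raoufi [DGR20]; see also [GPPS26]. Supercritical sharpness for the random cluster representation of lattice $\varphi^4$ was proved in [GPPS25, GKPPS26]. These works concern a fixed lattice and give no estimates uniform in its spacing.

We borrow from [DGR20] the principle that a long random current cluster has many chances to meet the infinite one. We also use random currents [Aiz82], the Ising approximation of [SG73] (combined with currents in [GPPS22]), the random walk representation [BFS82], and the Lebowitz–Pfister argument for surface tension [LP81]. Extracting a sparse set of large capacity from a path is familiar from [Rat15].

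## 2 Main technical results

We work on the lattice $\mathbf T=(\varepsilon\mathbf Z/\ell\mathbf Z)^3$, where $\ell\in\mathbf N$ and $\varepsilon$ is a negative power of $2$. Integrals, convolutions and $L^p$ norms refer to $\varepsilon^3$ times the counting measure. We write $\delta_0=\varepsilon^{-3}\mathbf 1_0$, $\phi(f)=\int f\phi$ and $\phi(A)=\int_A\phi$. The supremum distance from $x$ to $0$ is $|x|$, and $|x|_\varepsilon=|x|\vee\varepsilon$. The symbol $\square$ denotes a unit cube with integer corners.

Let $G^0_m=(m^2-\Delta)^{-1}$ and $a_m=-3\lambda G_m^0(0)+6\lambda^2\int(G^0_m)^3$. For a field $h$ and a potential $V\ge0$, let $\langle\cdot\rangle_{r,h,V}$ be the probability measure proportional to
$$\exp\Big(-\int\Big(\tfrac12|\nabla\phi|^2+\tfrac12(r+a_1+V)\phi^2+\tfrac\lambda4\phi^4-h\phi\Big)\Big)d\phi .\tag{2.1}$$
We omit subscripts that are clear from the context. Unless stated otherwise, $V=0$ and $h\in(0,1]$ is constant. We write $Z(r,h)$ for the partition function and $\langle\cdot\,;\cdot\rangle$ for covariance, and we set
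$$M=M(r,h)=\langle\phi_0\rangle,\qquad S(x)=\langle\phi_0\phi_x\rangle,\qquad m_V(x)=\langle\phi_x\rangle_V .$$

We use the following classical inequalities; see [SG73, GJ87, FSS76].

* **GKS.** If $h\ge0$, monomials have non-negative expectations and covariances. Their expectations therefore increase with $h$ and decrease with $r+V$.
* **FKG.** For any $h$, increasing functions are positively correlated.
* **GHS.** If $h\ge0$, third cumulants are non-positive. In particular $M$ is concave in $h\ge0$.
* **Lebowitz.** If $h=0$, fourth cumulants are non-positive.
* **Gaussian domination.** If $h$ is constant, $V=0$ and $\int f=0$, then $\langle e^{\phi(f)}\rangle\le e^{\frac12\int f(-\Delta)^{-1}f}$.

The next theorem collects what we need about the continuum model.

**Theorem 2.1.**

1. *For $h=V=0$, the measures (2.1) converge weakly to $\mu_\ell$ as $\varepsilon\to0$.*
2. *The family $(\mu_\ell)$ is tight in a weighted Besov space on which (1.1) defines a Markov semigroup $\mathcal P_t$. Every accumulation point is invariant. Solutions are continuous in time as distributions, and the solution map commutes with joint translations of the initial condition and the noise.*
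3. *If $r=1$ and $\lambda$ is small, then $\mu_\ell$ converges to a Euclidean invariant measure.*
4. *For every $r$, the mean of $\mu_{\ell,1}$ is bounded uniformly in $\ell$.*

*Proof.* The first three items are in [DHYZ25, Lemma 2.19, Theorems 2.4, 2.5, 2.18 and their proofs]; see also [Par75] for the first. The field there is our $\phi/\sqrt2$ and the coupling is $2\lambda$. A general $r$ amounts to a finite shift of the second counterterm [DHYZ25, Remark 1.1].

For the last item, let $F\in C_b^2$ with $|F'|\le1$. The measure proportional to $e^{F(\int\phi)}\mu_\ell$ is invariant for (1.1) with an additional forcing bounded by $1$ [DHYZ25, Theorem 2.2]. The space-time localisation bound ([MW20], [DHYZ25, Theorem A.2]) controls its local moments uniformly in $\ell$ and $F$. Now let $F$ tend to the identity. ∎

By the Lebowitz inequality, fourth moments of $\phi(f)$, $f\ge0$, are controlled by variances, so tightness bounds the variances. GHS then bounds exponential moments. Hence the first item extends to convergence of moments, also with a field $h$.

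**Convention.** The parameter $r$ ranges over an arbitrary bounded interval. Constants may depend on this interval and on $\lambda$, but never on $\varepsilon$, $\ell$ or $V$, and not on $h$ unless we say so. We always take $\varepsilon$ small enough depending on $\ell$. By Theorem 2.1, we then have
$$M(r,1)\le C.\tag{2.2}$$

### 2.1 Truncated correlations

Our key estimate is the following.

**Theorem 2.2.** *For every $M_0>0$ there are $c,C>0$ with the following property. Let $h\in(0,\frac14]$, let $\ell\ge\ell_0(h,M_0)$ be a power of $2$, and suppose that $M(r,h)\ge M_0$. Then*
$$\langle\phi(\square);\phi(\square')\rangle\le Ce^{-c\operatorname{dist}(\square,\square')},\qquad|\partial_rM|\le C .$$

The Lebowitz–Pfister argument differentiates in the coupling between distinct points. In the continuum we can only vary the coefficient of $\phi^2$. The next result compares the two operations.

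**Proposition 2.3.** *Let $h\in(0,\frac12]$ and $f:\mathbf T\to[0,\frac12]$. Set $m_\pm(y)=\langle\phi_y\rangle_{h\pm f}$ and*
$$D(y,w)=\langle\phi_y\phi_w\rangle_{h+f}-\langle\phi_y\phi_w\rangle_{h-f}.$$
*Then $|m_+(y)m_-(w)-m_+(w)m_-(y)|\le D(y,w)$, and for every $R$,*
$$\iint_{|y-w|\le R}D(y,w)\,dy\,dw\le C_R\int D(y,y)\,dy .$$

The first inequality is due to Lebowitz [Leb77]. The proposition is proved in Section 4.2.

Here is the idea behind Theorem 2.2. The truncated correlation is the weight of a random current cluster that joins $\square$ to $\square'$ and avoids the ghost vertex. The rest of the system sees this cluster as a potential $V$. Avoiding the ghost costs a rate of order $m_V^2$ along the cluster (Section 4). A Harnack inequality bounds $m_V$ from below by its block averages (Section 3). It remains to show that these averages are rarely small (Section 5).

Gaussian domination alone cannot give an exponential bound for this event, since a line in $\mathbf R^3$ has sublinear capacity. It does give stretched exponential decay, and hence the bound on $\partial_rM$. With this bound, a surface tension argument based on Proposition 2.3 yields exponential decay.

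### 2.2 Applications

*Proof of Theorem 1.1.* Analyticity, regularity and Euclidean invariance follow from Proposition B.1 and Lemma 3.1. Reflection positivity is inherited from (2.1).

Apply Theorem 2.2 with $M_0=M^+(r)/2$. Let $\varepsilon\to0$, then $\ell\to\infty$, then $h\to0$. Since $\langle\phi_x;\phi_y\rangle\ge0$, this gives the covariance bound for linear $F,G$ and $f,g\ge0$.

For general $F,G,f,g$, write $\mathsf F,\mathsf G$ for the two observables. There are test functions $\tilde f,\tilde g\ge0$ such that $\phi(\tilde f)\pm\mathsf F$ and $\phi(\tilde g)\pm\mathsf G$ are increasing. Adding FKG inequalities gives
$$|\mathrm{Cov}(\mathsf F,\mathsf G)|\le\mathrm{Cov}(\phi(\tilde f),\phi(\tilde g)).$$
This proves the covariance bound, and hence ergodicity.

The vectors $e^{i\phi(f)}$, with $f$ compactly supported at positive times, are total in the OS Hilbert space. By the covariance bound, their components orthogonal to the vacuum have spectral measures supported in $[m,\infty)$. This proves the claim about the Hamiltonian. ∎

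*Proof of Theorem 1.2.* Let $\mu$ be an accumulation point of $(\mu_\ell)$. It is translation invariant and even. A bar will denote spatial ergodic averages under $\mu$.

Apply Proposition 2.3 with $f=h$ and mass parameter $r'$. Since $D(0,0)=-2\ell^{-3}\partial_{r'}\log\big(Z(r',2h)/Z(r',0)\big)$, we have
$$\int_r^{r+\delta}D(0,0)\,dr'\le Ch.$$
Choose $r'\in[r,r+\delta]$ with $D(0,0)\le Ch/\delta$. For a test function $g\ge0$, GKS gives
$$\langle\phi(g)^2\rangle_{r,0}\ge\langle\phi(g)^2\rangle_{r',0}\ge M(r+\delta,2h)^2\Big(\int g\Big)^2-C_g\frac h\delta .$$
The bound on $\partial_rM$ in Theorem 2.2 implies $M^+(r+\delta)\to M^+(r)$. Taking the limits in $\varepsilon,\ell,h,\delta$ in this order yields $\mu(\phi(g)^2)\ge(M^+\int g)^2$. Hence $\mu(\bar\phi^2)\ge(M^+)^2$.

Let $\mathsf F$ be a Lipschitz cylindrical function, and choose $g\ge0$ so that $\phi(g)\pm\mathsf F$ are increasing. By FKG, $\mu^+$ dominates $\mu$ stochastically, and $\mu^+$ is ergodic. Therefore, $\mu$-almost surely,
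$$\bar\phi\int g\pm\bar{\mathsf F}\le M^+\int g\pm\mu^+(\mathsf F).$$
In particular $\bar\phi\le M^+$. By symmetry and the previous paragraph, $\bar\phi=\pm M^+$ with equal probabilities. On $\{\bar\phi=M^+\}$ the last display gives $\bar{\mathsf F}=\mu^+(\mathsf F)$. Thus $\mu=\frac12(\mu^++\mu^-)$.

Finally, $\mu^+\mathcal P_t\le2\mu\mathcal P_t=2\mu$. The measure $\mu^+\mathcal P_t$ is a factor of the product of $\mu^+$ with white noise, so it is ergodic under translations. It must therefore equal $\mu^+$ or $\mu^-$. Continuity in $t$ excludes the second case. ∎

## 3 Harnack inequality for the magnetisation

This section bounds $m_V$ at a point from below in terms of its averages.

### 3.1 Random walk representation

We compare with a weakly coupled system. For a large power of two $b$, set
$$r_\star=b^2+a_b-a_1=b^2+O(b),\qquad K=r_\star-r\geq 1 .$$
Let $\langle\cdot\rangle_\star=\langle\cdot\rangle_{r_\star,0}$, with two-point function $G_\star$. Under $\phi\mapsto b^{-1/2}\phi(\cdot/b)$ this becomes the model with $r=1$ and coupling $\lambda/b$. Lemma A.1 gives, with constants independent of $b$,
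$$G_b^0(x)-b\le G_\star(x)\le C|x|_\varepsilon^{-1}e^{-cb|x|}.\tag{3.1}$$

Let $X$ be the walk with generator $\Delta$, and let $\zeta_T(z)=\int_0^T\delta_0(X_s-z)\,ds$. Define
$$\mathcal Z_V(\zeta)=e^{-\int((r+a_1+V)\zeta+\lambda\zeta^2)}\big\langle e^{-\lambda\int\zeta\phi^2}\big\rangle_V .$$
The integration by parts formula of [BFS82] reads
$$\langle\phi_yF\rangle_V=\int_0^\infty\mathbf E_y\Big[\mathcal Z_V(\zeta_T)\Big\langle\frac{\delta F}{\delta\phi(X_T)}+h(X_T)F\Big\rangle_{V+2\lambda\zeta_T}\Big]dT.\tag{3.2}$$
We have $\log\langle e^{-\lambda\int\zeta\phi^2}\rangle_V=-\lambda\int_0^1\int\zeta\langle\phi^2\rangle_{V+2s\lambda\zeta}\,ds$. So GKS shows that $\mathcal Z_V$ decreases in $h\ge0$, and gives the inequality in
$$\mathcal Z_V(\zeta+\zeta')=\mathcal Z_V(\zeta)\mathcal Z_{V+2\lambda\zeta}(\zeta'),\qquad\mathcal Z_{V+W}(\zeta)\ge e^{-\int W\zeta}\mathcal Z_V(\zeta)\quad(W\ge0).\tag{3.3}$$
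To *cut* a walk means to apply the identity in (3.3) together with the Markov property.

Set
$$\mathcal G^u_V(y,w)=\int_0^\infty e^{-uT}\mathbf E_y[\mathcal Z_V(\zeta_T)\delta_0(X_T-w)]\,dT,$$
omitting $u$ or $V$ when they vanish. From (3.2), (3.3) and GKS we get
$$m_V(y)=h\int\mathcal G_V(y,w)\,dw,\qquad\mathcal G_V\le S\le\mathcal G+M^2,\qquad\mathcal G_V^K\le G_\star .\tag{3.4}$$
Keeping only walks of duration at least $T$ in the formula for $m_V$ gives
$$\mathbf E_y[\mathcal Z_V(\zeta_T)\,m_{V+2\lambda\zeta_T}(X_T)]\le m_V(y).\tag{3.5}$$
Iterating (3.2) and using GKS gives
$$\langle\phi_{y_1}\cdots\phi_{y_n}\rangle\le\sum_\pi M^{n-2|\pi|}\prod_{\{i,j\}\in\pi}\mathcal G(y_i-y_j),\tag{3.6}$$
where $\pi$ runs over partial pairings. Finally, inserting $1=e^{-KT}+K\int_0^Te^{-K(T-s)}ds$ and cutting at time $s$ gives
$$\mathcal G\le\mathcal G^K+K\,\mathcal G*G_\star .\tag{3.7}$$

**Lemma 3.1.** *At $h=1$ we have $\|\mathcal G\|_1+\|\mathcal G\|_2\le C$, and $\|\mathcal G*g\|_\infty\le C\|G_\star*g\|_\infty$ for $g\ge0$. For every field with values in $[0,1]$, we have $\langle\phi_x\phi_y\rangle\le C(1+|x-y|_\varepsilon^{-1})$.*

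*Proof.* At $h=1$ we have $\|\mathcal G\|_1=M(r,1)\le C$, and (3.7) gives $\mathcal G\le G_\star*(\delta_0+K\mathcal G)$. This proves the first two claims. It also gives $\mathcal G\le G_\star+K\|\mathcal G\|_2\|G_\star\|_2$. The last claim now follows from (3.4) and GKS. ∎

The last bound does not refer to $b$. By (3.1), we may therefore fix $b$ so large that
$$2\lambda\int G_\star S\le\tfrac12.\tag{3.8}$$
We also fix $c_1>0$ such that $G_\star\le Ck$, where $k(x)=|x|_\varepsilon^{-1}e^{-2c_1|x|}$.

### 3.2 Lower bounds

**Proposition 3.2.** *For all $V,W\ge0$, $y\in\mathbf T$ and $R\geq1$,*
$$m_{V+W}(y)\ge m_V(y)\exp\Big(-\frac{S*(Wm_V)(y)}{m_V(y)}\Big)\ge m_V(y)-S*(Wm_V)(y),\tag{3.9}$$
$$\int_{|w-y|\le R}m_V(w)\,dw\le C_R\big(m_V(y)+k*(Vm_V)(y)\big).\tag{3.10}$$

*Proof.* Formula (3.4) writes $m_V(y)$ as the mass of a measure on walks. Cutting at time $s$ shows that the integral of $\int_0^TW(X_s)ds$ against this measure is at most $S*(Wm_V)(y)$. So (3.9) follows from (3.3) and Jensen's inequality.

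For (3.10), we bound the following quantity from both sides:
$$\Xi(y)=\int_0^\infty Ke^{-KT}\,\mathbf E_y[\mathcal Z_0(\zeta_T)\,m_{V+2\lambda\zeta_T}(X_T)]\,dT .$$

*Upper bound.* Insert
$$1=e^{-\int_0^TV(X_u)du}+\int_0^TV(X_s)e^{-\int_s^TV(X_u)du}\,ds .$$
By (3.3) and (3.5), the first term contributes at most $m_V(y)$.

In the second term, cut at time $s$ and let $\zeta'$ be the local time of the remaining piece. By (3.3),
$$\mathcal Z_{2\lambda\zeta_s}(\zeta')e^{-\int V\zeta'}\le\mathcal Z_{V+2\lambda\zeta_s}(\zeta').$$
By (3.5), this piece contributes at most $m_{V+2\lambda\zeta_s}(X_s)\le m_V(X_s)$. Hence $\Xi\le m_V+\mathcal G^K*(Vm_V)$.

*Lower bound.* By (3.9),
$$m_{V+2\lambda\zeta_T}(X_T)\ge m_V(X_T)-2\lambda\int_0^TS(X_T-X_s)\,m_V(X_s)\,ds .$$
The first term contributes $K\mathcal G^K*m_V$. After cutting at time $s$ and using (3.4), the second is at most $2\lambda\int G_\star S$ times the same quantity. By (3.8), we conclude that
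$$\tfrac K2\,\mathcal G^K*m_V\le m_V+G_\star*(Vm_V).\tag{3.11}$$

By (3.4), (3.7) and GKS, $\mathcal G^K\ge G_\star-M^2-KS*G_\star\ge G_b^0-C$. So there is a fixed $\delta>0$ with $\frac K2\mathcal G^K\ge\mathbf 1_{|x|\le\delta}$. Iterate (3.11) with this indicator as the kernel. After a number of steps depending only on $R$ and $\delta$, its convolution power is bounded below on $\{|x|\le R\}$. This gives (3.10). ∎

To measure the size of $V$, define, for a unit cube $\square$ and a cube $B$,
$$\vartheta(\square)=\sum_{j:\ \varepsilon\le2^{-j}\le1}2^j\max_Q\int_QV,\qquad\Theta(B)=\sum_\square e^{-c_1\operatorname{dist}(\square,B)}\vartheta(\square).$$
Here $Q$ runs over the dyadic subcubes of $\square$ of side $2^{-j}$. A dyadic decomposition gives $\int_\square|y-z|_\varepsilon^{-1}V(z)\,dz\le C\vartheta(\square)$ for every $y$.

**Corollary 3.3.** *For all $L,A,\eta>0$ there is $c>0$ with the following property. If a cube $B$ of side $L$ satisfies $\Theta(B)\le A$ and $\int_Bm_V\ge\eta$, then $m_V\ge c$ on $B$.*

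*Proof.* Write $V=V'+W$, where $W$ is the restriction of $V$ to the unit cubes within distance $R$ of $B$. On $B$ we have $k*V'\le CAe^{-c_1R}$ and $S*W\le CAe^{c_1R}$. Also $m_V\le m_{V'}\le C$.

For $R$ large depending on $L,A,\eta$, (3.10) gives $m_{V'}\ge c'$ on $B$. Now apply (3.9) to $V'$ and $W$. ∎

## 4 Clusters as random potentials

In this section $\varepsilon$ and $\ell$ are fixed, and $o(1)$ and $O(\cdot)$ refer to the limit $N\to\infty$ introduced below.

### 4.1 Ising approximation

Replace each site $x$ by a group of $N$ Ising spins, and put
$$\phi_x=\alpha N^{-3/4}\sum_{u\in x}\sigma_u,\qquad\alpha^4=(3\lambda\varepsilon^3)^{-1}.$$
Couple the spins within each group with strength
$$J=N^{-1}-\varepsilon^3\alpha^2N^{-3/2}(r+a_1+6\varepsilon^{-2}).$$
Insert the expression for $\phi$ in the nearest neighbour and field terms of (2.1). The field is represented by edges to a ghost $\mathfrak g$ with $\sigma_{\mathfrak g}=1$. For large $N$ this is a ferromagnet.

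Write $\langle\cdot\rangle_{\setminus\mathcal C}$ for the model with a set $\mathcal C$ of spins deleted, and set
$$m^{\mathcal C}(x)=\langle\phi_x\rangle_{\setminus\mathcal C},\qquad V^{\mathcal C}(x)=3\lambda\alpha^2N^{-1/2}|\mathcal C\cap x| .$$
Deleting $\kappa\sqrt N$ spins from the group $x$ multiplies the limiting density by $e^{-\kappa\phi_x^2/2\alpha^2}$. Hence, by [SG73], if $V^{\mathcal C}\to V$ then $\langle\cdot\rangle_{\setminus\mathcal C}\to\langle\cdot\rangle_V$ on continuous functions of at most Gaussian growth.

A *current* $n$ assigns a non-negative integer to each edge. Its sources $\partial n$ are its vertices of odd degree, and its weight is $w(n)=\prod_eJ_e^{n_e}/n_e!$. Clusters are formed by the edges with $n_e>0$.

For two replicas, set $\tau=\sigma\sigma'$ and
$$t=\tfrac12(\sigma+\sigma')=\sigma\mathbf 1_{\tau=1},\qquad q=\tfrac12(\sigma-\sigma')=\sigma\mathbf 1_{\tau=-1}.$$
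At lattice sites we use the same letters for $\frac12(\phi\pm\phi')$. Expanding the exponentials gives
$$\prod_{e=uv}e^{J_e(\sigma_u\sigma_v+\sigma'_u\sigma'_v)}=\sum_n\prod_e\frac{(2J_e)^{n_e}}{n_e!}\ \sigma_{\partial n}\,\mathbf 1\{\tau\text{ is constant on each cluster of }n\}.\tag{4.1}$$
Here $n=n_1+n_2$ is the sum of the currents of the two replicas. Summing over the currents outside a given cluster $\mathcal C$ restores the two replicas with $\mathcal C$ deleted.

We also use the switching lemma [Aiz82] in the form of [ADS15]. If $n_1$ lives on a subgraph $H$ containing $u$ and $v$, then
$$\sum_{\partial n_1=\emptyset,\ \partial n_2=A}w(n_1)w(n_2)\mathbf 1\{u\leftrightarrow v\text{ in }(n_1+n_2)|_H\}=\sum_{\partial n_1=\{u,v\},\ \partial n_2=A\triangle\{u,v\}}w(n_1)w(n_2).$$

### 4.2 Proof of Proposition 2.3

Take replicas with fields $h+f$ and $h-f$. Represent $f$ by a second ghost $\mathfrak g'$ with $\sigma_{\mathfrak g'}=1=-\sigma'_{\mathfrak g'}$. By (4.1), the two ghosts are never connected.

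Expand according to the cluster $\mathcal C$ of $\mathfrak g'$. Outside $\mathcal C$ there remain two independent copies with field $h$. For each spin $u$ we thus obtain a non-negative measure $\mathbf K_u$ on sets $\mathcal C\ni u$ such that
$$\langle q_uF(t)\rangle=\mathbf K_u\big[\langle F(t)\rangle_{\setminus\mathcal C}\big].$$
We claim that
$$\mathbf K_u\big[\mathbf 1_{v\in\mathcal C}\langle t_w\rangle_{\setminus\mathcal C}\big]\le\langle\sigma_u\sigma_v\rangle_f\,\langle q_vt_w\rangle,\tag{4.2}$$
and that the same holds with $t_w$ replaced by $1$.

The left side is the part of the expansion of $\langle q_ut_w\rangle$ in which $v\leftrightarrow\mathfrak g'$. Group its terms according to the cluster of $\mathfrak g$. On the complement of that cluster, we sum over currents with sources $\{u,\mathfrak g'\}$ that connect $v$ to $\mathfrak g'$.

By (4.1), this sum is the expansion of $\langle\sigma_u\tau_v\rangle=\langle\sigma_u\sigma_v\rangle\langle\sigma_v\rangle$ for two copies with field $f$ on the complement. The corresponding sum for $\langle q_vt_w\rangle$ is the expansion of $\langle\sigma_v\rangle$ in the same system. GKS now gives (4.2).

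Sum (4.2) over the spins of each group. The version without $t_w$ shows that $V^{\mathcal C}$ is tight. Passing to a subsequential limit in $N$, we obtain measures $\mathbf K_y$ on potentials such that
$$\langle q_yt_w\rangle=\mathbf K_y[m_V(w)],\qquad\mathbf K_y[V(z)m_V(z)]\le3\lambda\langle\phi_y\phi_z\rangle_f\,\langle q_zt_z\rangle .$$
In particular $\langle q_yt_w\rangle\ge0$. The first claim of the proposition follows from the identities
$$D(y,w)=2\langle q_yt_w+t_yq_w\rangle,\qquad m_+(y)m_-(w)-m_+(w)m_-(y)=2\langle q_yt_w-t_yq_w\rangle .$$
For the second, integrate (3.10) against $\mathbf K_y$ and use Lemma 3.1:
$$\int_{|w-y|\le R}\langle q_yt_w\rangle\,dw\le C_R\Big(\langle q_yt_y\rangle+\int k(y-z)(1+|y-z|_\varepsilon^{-1})\langle q_zt_z\rangle\,dz\Big).$$
In three dimensions the last kernel is integrable uniformly in $\varepsilon$. Integration over $y$ completes the proof. ∎

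### 4.3 The truncated two-point function

**Proposition 4.1.** *Let $\square\ne\square'$. There is a measure $\mathbf Q$ of total mass $\langle\phi(\square);\phi(\square')\rangle$ on pairs consisting of a potential $V\ge0$ and a finite sequence $x_0,\dots,x_{p+1}$ with $x_0\in\square$ and $x_{p+1}\in\square'$. It has the following properties.*

*(a) For $f\ge0$, we have $\mathbf Q[e^{-\int fm_V}]\le C\langle e^{-\phi(f)}\rangle$.*

*(b) For $g\ge0$, we have $\mathbf Q[e^{\int gV}]\le Ce^{6\lambda\int g^2}\langle e^{6\lambda\int g\phi\phi'}\rangle^{1/2}$, where $\phi'$ is an independent copy of $\phi$.*

*(c) Let $A_j,A_j'$, $j\le n$, be unions of unit cubes. The event that there are $i_1<\dots<i_n$ with $x_{i_j}\in A_j$ and $x_{i_j+1}\in A_j'$ for all $j$ has mass at most*
$$C^{n+1}\prod_j|A_j|e^{-c\operatorname{dist}(A_j,A_j')},$$
*where $|A_j|$ denotes volume.*

*(d) We have $\mathbf Q\big[\prod_{i=1}^p(1+c\,m_V(x_i)^2)\big]\le C$.*

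*Proof.* **Construction.** Let $J_\star$ be the value of $J$ at $r_\star$. Split each edge within a group into two parallel edges with couplings $J_\star$ and $J-J_\star=\varepsilon^3\alpha^2N^{-3/2}K$. Call the second one *marked*.

Consider spins $u$ over $\square$ and $v$ over $\square'$, and currents with $\partial n_1=\{u,v\}$ and $\partial n_2=\emptyset$. Require that the cluster $\mathcal C$ of $u$ in $n_1+n_2$ does not contain $\mathfrak g$. Let $\mathbf Q^N$ give such a configuration the weight
$$(\varepsilon^3\alpha N^{-3/4})^2\,w(n_1)w(n_2)\Big/\Big(\sum_{\partial n=\emptyset}w(n)\Big)^2 .$$
Set $V=V^{\mathcal C}$. Let $x_0$ and $x_{p+1}$ be the sites of $u$ and $v$. Let $x_1,\dots,x_p$ be the sites of the successive marked edges on the backbone of $n_1$, which is recalled below.

By (4.1),
$$\mathbf Q^N\big[\langle F(t)\rangle_{\setminus\mathcal C}\big]=2\langle q(\square)q(\square')F(t)\rangle.\tag{4.3}$$
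For $F=1$ this identifies the total mass.

We prove the four bounds for $\mathbf Q^N$ as $N\to\infty$. The proofs of (b) and (c) also show that $V$ and $p$ are tight. We take for $\mathbf Q$ a subsequential limit, to which the bounds pass by Fatou's lemma.

**(a)** Jensen's inequality gives $e^{-\int fm^{\mathcal C}}\le\langle e^{-t(f)}\rangle_{\setminus\mathcal C}$. Apply (4.3), the Cauchy–Schwarz inequality and $\langle e^{-2t(f)}\rangle=\langle e^{-\phi(f)}\rangle^2$. The moments of $q(\square)$ are bounded by (3.6) and Lemma 3.1.

**(b)** Put $g_z=\alpha^{-2}N^{-1/2}g(x)$ for $z\in x$, so that $\sum_{z\in\mathcal C}g_z=\int gV$. Expand $\langle\phi(\square)\phi(\square')e^{\sum g_z\tau_z}\rangle$ using (4.1). Every cluster contributes a factor of at least $1$, and $\mathcal C$ contributes $\cosh\int gV$. This expectation is therefore at least $\frac12\mathbf Q^N[e^{\int gV}]$.

Given $\phi$ and $\phi'$, the spins of each replica are uniformly arranged within each group. Hoeffding's inequality for sampling without replacement bounds the conditional expectation of $e^{\sum g_z\tau_z}$ by
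$$\exp\Big(3\lambda\int g\phi\phi'+6\lambda\int g^2\Big).$$
The Cauchy–Schwarz inequality gives (b).

**(c)** The backbone is the path from $u$ to $v$ obtained by always following the first unexplored edge with odd current. Its weights $\rho_E(\gamma)$ on an edge set $E$ have the following properties [Aiz82, AF86].

* Their sum over paths from $z$ stopped at the first visit to $z'$ is $\langle\sigma_z\sigma_{z'}\rangle_E$.
* They factorise as $\rho_E(\gamma_1\gamma_2)=\rho_E(\gamma_1)\rho_{E'}(\gamma_2)$, where $E'\subset E$ is determined by $\gamma_1$.
* They do not decrease when edges not used by $\gamma$ are removed from $E$.

Allowing repeated visits to $z'$ multiplies the first sum by $1+o(1)$. Indeed, each excursion from $z'$ has total weight at most $\sum_wJ_{z'w}\langle\sigma_w\sigma_{z'}\rangle=O(N^{-1/2})$.

Cut the backbone at the marked edges with indices $i_j$ and $i_j+1$, and sum over the pieces, starting with the last one. The piece between $i_j$ and $i_j+1$ avoids marked edges and the ghost, so in the limit it contributes at most $G_\star$. Every other piece contributes at most $S$. Each marked edge at which we cut contributes $K\int dx$.

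Regard kernels as convolution operators and set $\mathcal S=1+KS$, where the identity accounts for coinciding indices. In the limit, the mass in question is at most
$$K^{-1}\int\mathbf 1_\square\,\mathcal S\,\mathbf 1_{A_1}KG_\star\mathbf 1_{A_1'}\,\mathcal S\cdots\mathcal S\,\mathbf 1_{A_n}KG_\star\mathbf 1_{A_n'}\,\mathcal S\,\mathbf 1_{\square'} .$$
Lemma 3.1 and (3.1) now give (c). Cutting at a single marked edge bounds $\mathbf Q^N[p]$ uniformly in $N$.

**(d)** Let $\Gamma\subset\mathcal C$ be the cluster of $u$ in $n_1$ alone. Drop the constraint $\mathfrak g\notin\mathcal C$ for the moment, but keep $\mathfrak g\notin\Gamma$. Condition on the values of $n_1$ on the edges meeting $\Gamma$. Let $H$ be the graph induced on the complement of $\Gamma$. Then $n_1|_H$ and $n_2$ are independent sourceless currents.

Give each unit of $n_2$ between $\Gamma$ and $H$ an independent uniform label in $[0,1]$. At time $a$, reveal:

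* the units with label at most $a$;
* the clusters in $(n_1+n_2)|_H$ of their endpoints;
* both currents on all edges meeting these clusters.

Kill the process when it finds $\mathfrak g$.

While the process is alive, the unrevealed part of $n_1$ is a sourceless current on the unexplored part $H_a$ of $H$. The unrevealed part of $n_2$ is an independent current on $H_a\cup\Gamma$ with a known source set $A\subset\Gamma$. Its couplings between $\Gamma$ and $H_a$ are multiplied by $1-a$. Write $\langle\cdot\rangle_a$ for the corresponding Ising model.

The killing rate through an edge $zw$, with $z\in\Gamma$ and $w\in H_a$, is $(1-a)^{-1}$ times the conditional expectation of $n_2(zw)\mathbf 1\{w\leftrightarrow\mathfrak g\text{ in }H_a\}$. Remove one unit from this edge and apply the switching lemma. The rate equals
$$J_{zw}\langle\sigma_w\rangle_{H_a}\frac{\langle\sigma_A\sigma_z\rangle_a}{\langle\sigma_A\rangle_a}\ge J_{zw}\langle\sigma_w\rangle_{H_a}\langle\sigma_z\rangle_a,$$
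where the inequality is GKS.

On the event $\mathfrak g\notin\mathcal C$, the process survives and $H_a$ contains the complement of $\mathcal C$. Let $a\le\frac12$, $z\in\Gamma\cap x$ and $Y=\frac J2\sum_{w\in x\setminus\mathcal C}\sigma_w$. By GKS, uniformly in $\mathcal C$,
$$\langle\sigma_z\rangle_a\ge\frac{\langle\sinh Y\rangle_{\setminus\mathcal C}}{\langle\cosh Y\rangle_{\setminus\mathcal C}}\ge(1-o(1))\langle Y\rangle_{\setminus\mathcal C}=\frac{1-o(1)}{2\alpha N^{1/4}}\,m^{\mathcal C}(x).$$
For $a\le\frac12$, the total killing rate is therefore at least $(\frac12-o(1))\Sigma$, where
$$\Sigma=\alpha^{-2}N^{-1/2}\sum_x|\Gamma\cap x|\,m^{\mathcal C}(x)^2 .$$
The indicator of survival times the exponential of the integrated rate is a supermartingale. For large $N$ we obtain
$$\mathbf Q^N[e^{\Sigma/5}]\le\langle\phi(\square)\phi(\square')\rangle\le C.\tag{4.4}$$

It remains to pass from $\Gamma$ to the marked edges. Consider the number of units of $n_1$ joining a given spin $z\in x$ to its own group. Its sixth factorial moment is at most
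$$\Big\langle\phi(\square)\phi(\square')\Big(J\sum_{w\in x\setminus\{z\}}\sigma_w\Big)^6\Big\rangle=O(N^{-3/2}).$$
So, after discarding an event of mass $o(1)$, there are at most $3|\Gamma\cap x|$ units within $\Gamma\cap x$ for every $x$.

Condition on the currents with parallel edges merged. Each of these units is then marked independently, with probability
$$\frac{J-J_\star}{J}=(1+o(1))\frac K{3\lambda}\alpha^{-2}N^{-1/2}.$$
The conditional expectation of $\prod_i(1+c\,m^{\mathcal C}(x_i)^2)$ is thus at most $\exp((1+o(1))cK\Sigma/\lambda)$. With $c=\lambda/6K$, the claim follows from (4.4). ∎

## 5 Decay of correlations

From now on the assumptions of Theorem 2.2 are in force, and constants may depend on $M_0$. A *block* is a dyadic cube of side $L$, where $L$ is a large power of $2$.

### 5.1 Regularity of the potential

**Lemma 5.1.** *There is $\eta_L>0$ such that $\mathbf Q[\exp(\eta_L\sum_{B\in I}\Theta(B))]\le C^{|I|}$ for every non-empty set $I$ of blocks.*

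*Proof.* In this proof $\mathcal G$ and $M$ are taken at $h=1$. Let $g\ge0$ satisfy $\|\mathcal G*g\|_\infty\le\frac12$. Expand $\langle e^{\int g\phi\phi'}\rangle$ in powers of $g$, raise the field to $1$ by GKS, and apply (3.6) to both replicas.

The union of two partial pairings consists of paths and even cycles. The exponential formula therefore gives
$$\log\langle e^{\int g\phi\phi'}\rangle\le M^2\sum_{j\ge0}2^{-j}\int g+\sum_{j\ge1}\operatorname{tr}(\sqrt g\,\mathcal G\sqrt g)^{2j}\le C\int(g+g^2).$$
For the last step, the operator $\sqrt g\,\mathcal G\sqrt g$ has norm at most $\frac12$ by Schur's test. Its Hilbert–Schmidt norm is at most $\|\mathcal G\|_2\|g\|_2$.

Take $n$ distinct unit cubes and a dyadic subcube of side $2^{-j}$ in each. Let $g$ equal $\eta2^{5j/4}$ on these subcubes and $0$ elsewhere. For $\eta\le1$, Lemma 3.1 gives $\|\mathcal G*g\|_\infty\le C\eta$, and $\int(g+g^2)\le2n$. For a small fixed $\eta$, Proposition 4.1(b) then yields $\mathbf Q[e^{\int gV}]\le C^n$.

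Let $U_j$ be the sum of $\max_Q\int_QV$ over the $n$ unit cubes, at scale $2^{-j}$. Summing over the choice of subcubes gives $\mathbf Q[e^{\eta2^{5j/4}U_j}]\le(C8^j)^n$. Hölder's inequality then gives
$$\mathbf Q[e^{\eta2^{9j/8}U_j}]\le C^n\qquad\text{uniformly in }j.$$
Since $\sum_j2^{-j/8}<\infty$, convexity yields $\mathbf Q[e^{\eta'\sum\vartheta(\square)}]\le C^n$ for some $\eta'>0$.

Finally, $\sum_{B\in I}\Theta(B)$ is a weighted sum of such expressions with $n=|I|$, indexed by the position of $\square$ relative to $B$. The weights sum to at most $CL^3$. A second use of convexity concludes the proof. ∎

### 5.2 Reduction to thin sets

Let $\theta\in\{\frac32,3\}$. A set $I$ of blocks is *$\theta$-thin* if every dyadic cube of side $2^aL$, $a\ge0$, contains at most $\lceil\theta^a\rceil$ of them. For $s\ge1$ put
$$f_I=sL^{-3}\sum_{B\in I}\mathbf 1_B .$$
Note that $\int f_I=s|I|\le s\ell^2$.

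We say that $(P_\theta)$ holds if, for every $s$, all $L\ge L_0(s,M_0)$ and all $\ell\ge\ell_0(h,s,L,M_0)$,
$$\langle e^{-\phi(f_I)}\rangle\le e^{-sM|I|/4}\qquad\text{for every $\theta$-thin }I.$$

**Proposition 5.2.** *If $(P_\theta)$ holds, then $\langle\phi(\square);\phi(\square')\rangle\le Ce^{-cR^\gamma}$, where $R=\operatorname{dist}(\square,\square')$. Here $\gamma=\frac13$ if $\theta=\frac32$, and $\gamma=1$ if $\theta=3$.*

*Proof.* **Extraction of a thin set.** Given $(x_i)$, let $B_1$ be the block containing $x_0$. Suppose that $B_1,\dots,B_j$ have been chosen. Let $Q_j\supset B_j$ be the largest dyadic cube, of side $2^aL$ say, that contains at least $\theta^a$ of these blocks. Write $r_j=2^a$.

If $x_{p+1}\in Q_j$, stop and set $n=j$. Otherwise let $i_j$ be the last index with $x_{i_j}\in Q_j$, and let $B_{j+1}$ be the block containing $x_{i_j+1}$.

No later block lies in $Q_j$. Hence $I=\{B_1,\dots,B_n\}$ is $\theta$-thin and the $Q_j$ are distinct. At most $n\theta^{-a}$ of them have $r_j=2^a$. It follows that $\prod r_j\le C^n$. It also follows that $\sum r_j\le3n$ if $\theta=3$, and $\sum r_j\le n^3$ if $\theta=\frac32$.

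Let $d=L^{-1}\sum_{j<n}\operatorname{dist}(Q_j,B_{j+1})$. Since $R\le L(d+\sum r_j)$, we have
$$n\vee d\ge n_0:=(R/4L)^\gamma .$$

**Counting.** The cube $Q_j$ is determined by $B_1,\dots,B_j$, and $\sum_Be^{-\operatorname{dist}(Q_j,B)/L}\le Cr_j^3$. Together with $\prod r_j\le C^n$, this gives an absolute constant $C_1$ such that
$$\sum e^{-d}\le C_1^n,\tag{5.1}$$
where the sum is over all possible block sequences of length $n$.

By Proposition 4.1(c), each sequence has mass at most $(CL^3)^ne^{-cLd}$. If $d>n$ and $L$ is large, this is at most $(2C_1)^{-n}e^{-2d}$. By (5.1), the event $d>n$ has mass at most $e^{-n_0}$.

Also by (5.1), there are at most $(eC_1)^n$ sequences of length $n$ with $d\le n$.

**Bad sequences.** Choose $s$ with $e^{sM_0/8}\ge e^2C_1$, and then choose $L$ large. For a fixed $\theta$-thin set $I$ of size $n$, Proposition 4.1(a) and $(P_\theta)$ give
$$\mathbf Q\Big[\sum_{B\in I}L^{-3}\int_Bm_V\le\frac{Mn}8\Big]\le Ce^{-sMn/8}\le C(e^2C_1)^{-n}.$$
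By Lemma 5.1, the event $\sum_{B\in I}\Theta(B)>An$ obeys the same bound once $A$ is large. So the configurations with $d\le n$ whose extracted set satisfies either event have mass at most $Ce^{-n_0}$.

**Good sequences.** In every remaining configuration, $n\ge n_0$. Since $m_V\le M$, the average of $m_V$ is at least $M/16$ on at least $n/16$ blocks. At least $n/32$ of these also satisfy $\Theta(B)\le32A$. By Corollary 3.3, $m_V\ge c$ on these blocks.

Every $B_j$ with $1<j<n$ contains one of $x_1,\dots,x_p$. The product in Proposition 4.1(d) is therefore at least $(1+c')^{n_0/32-2}$. Hence the remaining mass is at most $Ce^{-cn_0}$. ∎

### 5.3 Proof of Theorem 2.2

Throughout, $f=f_I$ and $n=|I|$.

**(A) Proof of $(P_{3/2})$.** Let $\bar f=sn/\ell^3$, which is at most $h/4$ for large $\ell$. Concavity of $M$ gives
$$\log\langle e^{-2\bar f\int\phi}\rangle\le-2snM(r,h/2)\le-snM .$$
The Green function of $-\Delta$ on functions of mean zero is bounded by $C|x|_\varepsilon^{-1}$. Gaussian domination and thinness give
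$$\log\langle e^{-2\phi(f-\bar f)}\rangle\le C\frac{s^2n}L\sum_{a\ge0}(3/4)^a .$$
For large $L$, the Cauchy–Schwarz inequality yields $(P_{3/2})$.

**(B) The derivative of the magnetisation.** Proposition 5.2 now shows that the susceptibility $\chi=\int\langle\phi_0;\phi_x\rangle dx$ is at most $C$. By GKS and GHS,
$$0\le-\partial_rM=\tfrac12\int\langle\phi_0;\phi_x^2\rangle\,dx\le M\chi\le C .$$
This is the second claim of the theorem. Applying it with $M_0/2$ in place of $M_0$, we find $\delta=\delta(M_0)>0$ such that
$$M_1:=M(r+\delta,h)\ge0.9\,M .$$

**(C) A trace inequality.** Let $I$ be $3$-thin. For a function $\psi$, let $\psi_Q$ be its average on $Q$ and $\bar\psi$ its average on $\mathbf T$. Let $[\psi]_Q$ be the sum of $|\psi_\square-\psi_{\square'}|$ over adjacent unit cubes in $Q$.

Let $Q$ be a dyadic cube of side $2^aL$ with parent $\hat Q$. The discrete $L^1$ Poincaré inequality gives
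$$|\psi_Q-\psi_{\hat Q}|\le C(2^aL)^{-2}[\psi]_{\hat Q}.$$
Telescoping over the ancestors of each block of $I$, we obtain
$$\Big|\int f(\psi-\bar\psi)\Big|\le\frac{Cs}{L^2}\sum_{a\ge0}(3/4)^a\,[\psi]_{\mathbf T}\le\frac{Cs}{L^2}[\psi]_{\mathbf T}.\tag{5.2}$$

**(D) Proof of $(P_3)$.** Take $L$ so large that $f\le\frac14$. For $u\in[0,1]$, set $r_u=r+(1-u)\delta$ and
$$F(u)=\log Z(r_u,h+uf)-\log Z(r_u,h-uf).$$
Let $m_\pm$ and $D$ be as in Proposition 2.3 for these two systems, and put $\psi=m_-/m_+$. By FKG and GKS, $|\psi|\le1$ and $m_+\ge M_1$. Proposition 2.3 gives
$$M_1^2[\psi]_{\mathbf T}\le C\int D(y,y)\,dy.$$
For $L$ large, (5.2) therefore implies
$$\begin{aligned}F'(u)&=\int fm_+(1+\psi)+\frac\delta2\int D(y,y)\,dy\\&\ge M_1\int f(1+\psi)+c[\psi]_{\mathbf T}\ \ge\ M_1(1+\bar\psi)sn .\end{aligned}\tag{5.3}$$

We next show that $\bar\psi$ is close to $1$. Adding $\pm uf$ to the field changes $\log Z$ by at most $Csn\le Cs\ell^2$. Convexity of $\log Z$ in the constant part of the field, followed by concavity of $M$, gives
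$$\ell^{-3}\int(m_+-m_-)\le M(r_u,1.01h)-M(r_u,0.99h)+\frac{Cs}{h\ell}\le0.02M+\frac{Cs}{h\ell}.$$
Thus $\bar\psi\ge0.9$ for large $\ell$. Since $F(0)=0$, (5.3) yields $F(1)\ge1.7Msn$.

On the other hand, GHS and step (B) give, for large $L$,
$$\log\langle e^{\phi(f)}\rangle\le Msn+\tfrac12\chi\int f^2\le1.1Msn .$$
Consequently $\log\langle e^{-\phi(f)}\rangle=\log\langle e^{\phi(f)}\rangle-F(1)\le-0.6Msn$. This proves $(P_3)$, and Proposition 5.2 completes the proof. ∎

## Appendix A Weak coupling estimates

The following lemma is obtained by the method of [BFS83].

**Lemma A.1.** *Let $r=1$, $h=0$, $\varepsilon\le1\le\ell$, and let $\lambda$ be small. Write $G^0=G_1^0$. Uniformly in $\varepsilon$ and $\ell$, the two-point function $G$ satisfies*
$$\|G-G^0\|_\infty\le1,\qquad\|(1-\Delta)(G-G^0)\|_2\le1,\qquad G(x)\le C|x|_\varepsilon^{-1}e^{-c|x|}.$$

*Proof.* Set $E=G-G^0$ and $\nu=6\lambda^2G^3$. Define
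$$\mathcal Nu=\int\nu(y)(u-u(\cdot+y))\,dy,\qquad\kappa=1+3\lambda E(0)+6\lambda^2\int\big((G^0)^3-G^3\big).$$
The Schwinger–Dyson equation and the skeleton inequalities of first and second order ([BFS83, Section 5]; see also [BD24, Section 4.2]) state that
$$\mathcal LG:=(-\Delta+\kappa+\mathcal N)G=\delta_0-\mathcal E,\qquad0\le\mathcal E\le54\lambda^3\big(G\,(G^2*G^2)\big)*G.\tag{A.1}$$

Suppose that $\|E\|_{L^1\cap L^\infty}\le1$. Then $|\kappa-1|\lesssim\lambda$. Since $\|G\|_{5/2}\lesssim1$, Young's inequality gives $\|\mathcal E\|_{L^1\cap L^2}\lesssim\lambda^3$. Since $\|G^0-G^0(\cdot+y)\|_{L^1\cap L^2}\lesssim|y|^{1/2}\wedge1$, we also have $\|\mathcal NG^0\|_{L^1\cap L^2}\lesssim\lambda^2$. The identity
$$E=-\big((\kappa-1)G^0+\mathcal NG^0\big)*G-G^0*\mathcal E$$
then gives $\|E\|_{L^1\cap L^\infty}\lesssim\lambda$. By continuity in $\lambda$, starting from $\lambda=0$, this bound holds for all small $\lambda$.

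Equation (A.1) also gives $|\hat G|\lesssim\hat G^0$. Hence $\|\mathcal NG\|_2\lesssim\lambda^2$, and the second claim follows from (A.1).

For the third claim, let $w=e^{-a\langle x\rangle}$, where $\langle\cdot\rangle$ is $|\cdot|$ mollified at unit scale. Let $A=\max_{|x|\ge1}G/w$. If $a=0$, or if $a\le1$ and the maximum is attained in $\{|x|\le3\}$, then $A\le C_0$.

Otherwise, let $x$ be a maximiser. The function $G-Aw$ vanishes at $x$ and is non-positive on $\{|z|\ge1\}$. Since $\mathcal LG(x)\le0$,
$$A\,\mathcal Lw(x)\le\int_{|z|<1}\nu(z-x)G(z)\,dz\le C\lambda^2Aw(x).$$
Since $\nu$ is even,
$$\frac{\mathcal Lw}w\ge\frac12-Ca-C\int\frac{\nu(y)(|y|^2\wedge1)}{w(y)}\,dy\ge\frac12-Ca-C\lambda^2(1+A).$$
For small $a$ and $\lambda$ this forces $A\ge2C_0$. As $A$ is continuous in $a$, we conclude that $A\le C_0$ for a fixed small $a>0$. ∎

## Appendix B Infinite volume limit at positive field

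We transfer Euclidean invariance from the weakly coupled theory by using it as a boundary condition, an idea going back to [FO76b]. In the limits $\varepsilon\to0$ and $\ell\to\infty$ below, constants may depend on $h$.

**Proposition B.1.** *For every $r$ and $h\in(0,1]$, the measures $\mu_{\ell,h}$ converge with their moments as $\ell\to\infty$. The limits converge with their moments as $h\searrow0$. All the limiting measures are Euclidean invariant, and their exponential moments satisfy*
$$\mu(e^{\phi(f)})\le\exp(C\|f\|_1+C\|f\|_2^2).$$

*Proof.* On the lattice, the last bound follows from GKS, (3.6) and Lemma 3.1. It therefore suffices to consider monomials $F=\prod_i\phi(f_i)$ with non-negative $f_i\in C_c^\infty$. Their expectations are monotone in $h$, so we only need to treat a fixed $h>0$.

**Localisation.** Let $\omega\in C_c^\infty(\mathbf R^3,[0,1])$ equal $1$ on $\{|x|\le R\}$. Let $\langle\cdot\rangle^\omega$ have potential $V=K(1-\omega)$ and field $h\omega$.

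Iterating (3.2) writes $\langle\phi_{y_1}\cdots\phi_{y_n}\rangle$ as a sum over families of walks. Each walk either joins two of the $y_i$, or starts at one of them and has a free endpoint $z$. By the monotonicity of $\mathcal Z$, passing to $\langle\cdot\rangle^\omega$ multiplies the weight of a family with total local time $\zeta$ by at least
$$1-\int V\zeta-\sum_z(1-\omega(z)).$$
Cutting the walk responsible for each error term gives
$$0\le\Big\langle\prod_j\phi_{y_j}\Big\rangle-\Big\langle\prod_j\phi_{y_j}\Big\rangle^\omega\le\sum_i\int_{|z|\ge R}\mathcal G(y_i-z)\Big\langle(K\phi_z+h)\prod_{j\ne i}\phi_{y_j}\Big\rangle dz .$$
Cutting also gives $\int_0^\infty T\,\mathbf E[\mathcal Z_0(\zeta_T)]\,dT\le(M/h)^2$. Hence, for every $T_0$,
$$\int_{|z|\ge R}\mathcal G\le\frac{(M/h)^2}{T_0}+e^{KT_0}\int_{|z|\ge R}G_\star .$$
Thus $\langle F\rangle-\langle F\rangle^\omega\to0$ as $R\to\infty$, uniformly in $\omega,\varepsilon,\ell$.

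It remains to show that $\lim_{\ell\to\infty}\lim_{\varepsilon\to0}\langle F\rangle^\omega$ exists and is unchanged when an isometry acts on both $F$ and $\omega$.

**The local density.** We have
$$\langle F\rangle^\omega=\frac{\langle Fe^U\rangle_\star}{\langle e^U\rangle_\star},\qquad U=\frac K2\int\omega\big(\phi^2-\langle\phi^2\rangle_\star\big)+h\phi(\omega).$$
The constant $K=b^2+a_b-a_1-r$ converges as $\varepsilon\to0$ and then $\ell\to\infty$.

By the Lebowitz inequality and Lemma 3.1, the variance of $\int\omega\phi^2$ is bounded for all zero field measures whose mass parameter is bounded below. Integrating this bound twice shows that its centred exponential moments are bounded. So $e^U$ is bounded in $L^2(\langle\cdot\rangle_\star)$.

Write $\phi=\phi^<+\phi^>$, where $\phi^<$ is given by the Fourier multiplier $\varrho(\delta p)$. Here $\varrho\in C_c^\infty$ is radial and equals $1$ near $0$. Let $U_\delta$ be $U$ with $\phi^2$ replaced by $\phi^<(2\phi-\phi^<)$. Then
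$$U-U_\delta=\tfrac K2Y,\qquad Y=\int\omega\big((\phi^>)^2-\langle(\phi^>)^2\rangle_\star\big).$$
Let $A=\sqrt\omega\,(1-\varrho(\delta p))^2(-\Delta)^{-1}\sqrt\omega$, so that $\|A\|_{\rm HS}^2\lesssim\delta$. Linearising the square with a white noise and using Gaussian domination gives, for small $\delta$,
$$\big\langle e^{\int\omega(\phi^>)^2}\big\rangle_\star\le\det(1-2A)^{-1/2}\le e^{\operatorname{tr}A+C\delta}.$$
The second bound of Lemma A.1 and the Cauchy–Schwarz inequality in Fourier space give
$$\Big|\operatorname{tr}A-\Big\langle\int\omega(\phi^>)^2\Big\rangle_\star\Big|\lesssim\delta^{1/2}.$$
Hence $\langle e^Y-1-Y\rangle_\star\lesssim\delta^{1/2}$. So $Y\to0$ in probability as $\delta\to0$, uniformly in $\varepsilon$ and $\ell$.

It follows that $\langle Fe^U\rangle_\star$ is uniformly approximated by $\langle F(e^{U_\delta}\wedge n)\rangle_\star$, with $n$ large and $\delta$ small. In the continuum, $U_\delta$ is a continuous function of the distribution $\phi$, and it is covariant under isometries. By Theorem 2.1 and scaling, $\langle\cdot\rangle_\star$ converges to a Euclidean invariant measure. This proves both convergence and invariance. ∎
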